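# Automorphy of Calabi–Yau motives of every odd rank, and Siegel cusp forms of weight g+1

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every odd n = 2g+1 ≥ 3 we consider an explicit one-parameter family of Calabi–Yau motives over ℚ, of rank n, whose monodromy contains SO_n. We prove that a positive proportion of its members are automorphic over ℚ itself, so their L-functions are entire. Combined with Arthur's classification, this gives infinitely many Siegel cusp forms of each genus g and weight g+1 whose standard L-functions are those of explicit varieties with Zariski dense Galois image.

## 1. Introduction

### Background

Van Geemen, Nygaard, van Straten and Okazaki [Ok] identified the L-functions of certain Siegel cusp forms of weight 3, and matched one of them with the cohomology of an explicit threefold. The forms treated in [Ok] are all lifts from GL₂. The underlying problem is to match varieties with automorphic forms when neither side comes from a smaller group.

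The best results I know of are the following.

* **Small rank.** Elliptic curves and rigid Calabi–Yau threefolds over ℚ are modular (see [GY] for the latter). Boxer, Calegari, Gee and Pilloni [BCGP] proved the modularity of a positive proportion of abelian surfaces over ℚ. Tsuzuki and Yamauchi [TY] proved mod 2 automorphy results for the mirror quintic.
* **Functorial lifts.** Newton and Thorne [NT] proved the automorphy of all symmetric powers of elliptic modular forms. These have arbitrary rank, but monodromy of type A₁.
* **Potential automorphy.** In arbitrary rank, regular self-dual motives become automorphic over an uncontrolled finite extension [HSBT, BLGHT, BLGGT, PT]. This gives meromorphic continuation of the L-function, but not holomorphy.

To my knowledge, no family with monodromy SO_n or Sp_n, n ≥ 7, was known to have a positive proportion of automorphic fibres. We give such a family for every odd n.

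### Results

Let n = 2g+1. Consider the variety

$$x_0x_1\cdots x_n=1,\qquad z^2=\prod_{i=0}^n(1-x_i)\ne0,\qquad x_0\neq-1 .$$

Since n is odd, it has the free involution (x_i, z) ↦ (1/x_i, z). Let W_n be the quotient. Let W_{n,u} be its fibre over u = x₀+1/x₀, where u ≠ ±2. For u in a number field F put

$$V_n(u)=H^{n-1}_c(W_{n,u}\otimes\overline F,\mathbb Q_\ell)^-(g),$$

where the minus sign denotes the (−1)-eigenspace of z ↦ −z. This is an n-dimensional orthogonal representation of G_F.

Write u = t+1/t. Over F(t), the variety W_{n,u} is open in a double cover of ℙ^{n−1} branched along 2n hyperplanes, so it is of Calabi–Yau type. Up to twist, V_n(u) is a descent to F of the hypergeometric motive with parameters (½,…,½; 1,…,1) at t.

We call V_n(u) *automorphic* if its Frobenius eigenvalues are, at almost all places, the Satake parameters of a regular algebraic self-dual **cuspidal** representation of GL_n(𝔸_F).

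**Theorem A.** Let n ≥ 3 be odd and let F be totally real. There is a thin set Θ ⊂ F such that V_n(u) is automorphic for every u ∈ F∖Θ satisfying:

1. every real conjugate of u lies in (−2,2);
2. v(u) < 0 for every place v dividing n.

If n is a prime power, (2) can be weakened to: v(2−u) ≤ 0 for every v dividing n.

For prime powers the exceptional set can be made explicit. Let P_q ∈ ℤ[x] be the monic polynomial with P_q(s+1/s) = s^q+s^{−q}.

**Theorem B.** Let n be a power of an odd prime ℓ. Let u ∈ ℚ∩(−2,2) satisfy v_ℓ(2−u) ≤ 0. Suppose that

* u ∉ P_ℓ(ℚ), and 4−u² is not ℓ times a square;
* v_p(2−u) is positive and odd for some prime p ∤ 2ℓ.

Then V_n(u) is automorphic.

For example, u = −3/2 satisfies these conditions for every ℓ ≠ 7. The resulting cusp forms on GL_n are unramified outside 2 and 7.

**Corollary C.** Let g ≥ 1 and n = 2g+1. The following hold for a positive proportion of u ∈ ℚ, ordered by height.

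1. L(s,V_n(u)) is entire, and the Zariski closure of the Galois image contains SO_n. These V_n(u) fall into infinitely many classes up to twist.
2. There is a holomorphic Siegel cusp eigenform of genus g and weight g+1, on a congruence subgroup, whose standard L-function is L(s, V_n(u)⊗det V_n(u)) at all good primes.

For g = 2 these are weight 3 forms, and the L-function is the degree five L-function of [Ok, Theorem 1.2].

Part (2) uses Arthur's classification [Ar] and inherits its dependence on the twisted weighted fundamental lemma (see the introduction of [BCGP]). Nothing else here uses [Ar]. We do not treat even n or real t.

### Method

Let q be the ℓ-part of n. Modulo ℓ, we show that V_n(u) is induced from V_{n/q}(u₁), up to a quadratic twist, where P_q(u₁) = u.

The descent from t to u does two things. When |u| < 2, the field F(u₁) is totally real, so the induced representation has automorphic lifts of regular weight. Also, its blocks are permuted by a dihedral group rather than a cyclic ℓ-group, which makes the image adequate even though ℓ divides n. Thorne's ordinary lifting theorem then gives an induction on the prime factors of n.

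Using congruences between rigid local systems to propagate modularity is an idea of Darmon [Da], in rank two. Using induced representations as a source of residual automorphy goes back to [CHT].

## 2. Preliminaries

Write ε for the cyclotomic character, χ_a for the quadratic character attached to √a, and φ for the quadratic character of a finite field. Frobenius elements are geometric. A bar denotes semisimplified reduction modulo ℓ.

### The sheaves

Let H_n(t) be the minus part of H_c^{n−1} of the variety

$$x_1\cdots x_n=t,\qquad z^2=\prod_{i=1}^n(1-x_i)\neq0 .$$

Taking x₀ = 1/t gives

$$V_n(u)|_{G_{F(t)}}\cong H_n(t)(g)\otimes\chi_{1-1/t}.\tag{2.1}$$

For n = 1 we have H₁(t) = χ_{1−t} and V₁(u) = χ_{2−u}.

For n > 1, put x_i = X_i/X_{i+1} for i < n and x_n = tX_n/X₁. The base of the double cover becomes the complement of 2n hyperplanes in ℙ^{n−1}. Their intersection pattern is constant over ℤ[1/2, t, 1/(t(1−t))], so there is a relative normal crossings compactification. Hence, after inverting ℓ, the H_n(t) form a lisse sheaf ℋ_n, and the V_n(u) form a lisse sheaf 𝒱_n on S = Spec ℤ[1/2, u, 1/(u²−4)].

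The sheaf ℋ_n is the n-fold multiplicative convolution of the Kummer sheaf φ(1−x). By Katz [Ka, Theorem 8.4.2]:

* ℋ_n is geometrically irreducible of rank n and pure of weight n−1, and the minus part of H_c^i vanishes for i ≠ n−1;
* ℋ_n is tame, and its local monodromy is a regular unipotent at 0, minus a regular unipotent at ∞, and a reflection at 1.

Thus 𝒱_n is irreducible and pure of weight 0, with rational traces. It is therefore self-dual, and it is orthogonal because its rank is odd. The regular unipotent monodromy and Schmid's theorem on limit Hodge structures show that the Hodge numbers of ℋ_n are h^{i,n−1−i} = 1 for 0 ≤ i < n.

By purity, V_n(u)(−g) embeds in the cohomology of a smooth projective compactification of W_{n,u}. So the semisimplifications of the V_n(u) form a pure weakly compatible system with Hodge–Tate weights −g,…,g.

For F totally real, Patrikis and Taylor [PT, Corollary 2.2] prove that such an orthogonal system is *strictly compatible*. This means that its Frobenius-semisimple Weil–Deligne representation at a place v is independent of ℓ, including when v divides ℓ.

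### The lifting theorem

We define automorphy of conjugate self-dual representations over CM fields as in §1. All our ranks are odd, so this differs from the usual normalization only by a Tate twist.

An absolutely irreducible finite group Γ ⊂ GL(V), over a field k of characteristic ℓ, is *adequate* if

* H¹(Γ,k) = 0,
* H¹(Γ, End(V)/k) = 0, and
* the semisimple elements of Γ span End(V).

This definition allows ℓ to divide dim V (see [T3, Definition 2.20] and [GHT, §1]). *Ordinary* has the meaning of [T1, §3], and includes regularity of the weights.

**Theorem 2.1** (Thorne [T1, Theorem 9.1], [T3, Corollary 7.3]). Let ℓ be odd and let E be an imaginary CM field with ζ_ℓ ∉ E. Let ρ and ρ′ be conjugate self-dual ℓ-adic representations of G_E, almost everywhere unramified and ordinary at all places above ℓ. Suppose that they have isomorphic reductions, that ρ̄(G_{E(ζ_ℓ)}) is adequate, and that ρ′ is automorphic. Then ρ is automorphic.

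The original statement asks that the automorphic representation be ι-ordinary. This follows from the ordinarity of ρ′ by local–global compatibility at ℓ; see [Ca] and [T2, §2].

We also use cyclic automorphic induction [AC], and solvable base change and descent [BLGGT, Lemma 2.2.2]. The latter says that, for a solvable Galois extension of totally real or CM fields over which a polarized representation stays irreducible, automorphy over the two fields is equivalent.

## 3. The congruence

Let n = qm, where q > 1 is a power of an odd prime ℓ. Choose s with s^q = t, and put

$$u_1=s+1/s,\qquad K=F(u_1),\qquad c=\frac{1-s^q}{(1-s)^q}.$$

Then P_q(u₁) = u. The function c is invariant under s ↦ 1/s, so it is a rational function of u₁. The character ε̄^{(n−m)/2} has order at most 2. Let χ be the product of χ_c with its {±1}-valued lift, and put

$$\sigma=V_m(u_1)\otimes\chi,\qquad I=\operatorname{Ind}_{G_K}^{G_F}\bar\sigma .$$

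**Proposition 3.1.** If [K:F] = q and I is absolutely irreducible, then V̄_n(u) ≅ I.

*Proof.* Let k = 𝔽_Q be the residue field at a place outside a suitable finite set, and reduce u and t there. Write t^Q = t^δ with δ = ±1. Let T be the group of x ∈ k̄^× with x^Q = x^δ. By the trace formula, Frobenius acts on V_n(u)(−g) with trace

$$a_n(u)=\sum_{\substack{x_i\in T\smallsetminus\{1\}\\ x_1\cdots x_n=t}}\varphi\Big((1-1/t)\prod_{i=1}^n(1-x_i)\Big).$$

Divide the coordinates into m blocks of length q, and let (ℤ/q)^m rotate the blocks. This ℓ-group preserves the summand, so modulo ℓ only its fixed points contribute. These are the tuples with a constant value y_j on the j-th block.

For such a tuple, s′ = y₁⋯y_m satisfies s′^q = t, and

$$(1-1/t)\prod_j(1-y_j)^q=c(s')\Big((1-1/s')\prod_j(1-y_j)\Big)^q .$$

Since t ≠ 1/t, the map s′ ↦ s′+1/s′ is a bijection from {s′ ∈ T : s′^q = t} to the set of roots of P_q(x) = u in k. Therefore

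$$a_n(u)\equiv\sum_{x\in k,\ P_q(x)=u}\varphi(c(x))\,a_m(x)\pmod\ell .$$

By Chebotarev, V̄_n(u) and I have the same trace. Traces of distinct irreducible representations are linearly independent over 𝔽̄_ℓ, so I occurs in V̄_n(u). Both have dimension n. ∎

Over L = F(ζ_q, s), the representation I is a sum of blocks V_i indexed by i ∈ ℤ/q. Since c·(1−1/s) equals 1−1/t up to a square, (2.1) gives

$$V_i\cong \overline{H}_m(\zeta_q^{\,i}s)\otimes\chi_{1-1/t}.\tag{3.1}$$

The group G_{F(ζ_q)} permutes the blocks through a subgroup of the dihedral group D = {i ↦ ±i+j}, which has order 2q.

## 4. Ordinarity

The first lemma is needed only for the weaker local condition when n is a prime power. Its proof uses Dwork's method of completely continuous operators.

**Lemma 4.1.** Let n be a power of an odd prime ℓ. Let k = 𝔽_Q with Q = ℓ^f, and let t ∈ k∖{0,1}. Form H_n(t) with coefficients of residue characteristic different from ℓ. Then its Frobenius eigenvalues have ℓ-adic valuations 0, f, …, (n−1)f.

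*Proof.* Let ω be the Teichmüller character, and put J_j = Σ_{x∈k^×} ω(x)^{−j}φ(1−x). Fourier inversion gives

$$\operatorname{tr}(\mathrm{Frob}\mid H_n(t))=\frac1{1-Q}\sum_{j=0}^{Q-2}(-J_j)^n\,\omega(t)^j.\tag{4.1}$$

*Step 1: a weight function.* Put h = (ℓ−1)/2, and let Γ_ℓ be Morita's gamma function. For y ∈ ℤ_ℓ with y ≡ d mod ℓ and 0 ≤ d < ℓ, define

$$w(y)=\frac{(-1)^d\,\Gamma_\ell(-y)\,\Gamma_\ell(\tfrac12+y)}{\Gamma_\ell(\tfrac12)}\cdot\begin{cases}1&d\le h,\\ \ell/2+y-d&d>h.\end{cases}$$

The reflection formula gives (−1)^dΓ_ℓ(−y) = −1/Γ_ℓ(1+y). For a positive integer M and Y ∈ ℓℤ_ℓ, the ratio Γ_ℓ(1+d+Y+M)/Γ_ℓ(1+d+Y) is a polynomial in Y with integer coefficients. Let M tend to −1/2 ℓ-adically and use the compactness of ℤ_ℓ[[Y]]. This shows that w(d+Y) is given by a series in ℤ_ℓ[[Y]].

The functional equation of Γ_ℓ gives

$$w(d)=(-1)^d\binom{-1/2}{d},\qquad w(-\tfrac12)=(-1)^h,\qquad w(-1)=\ell .$$

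*Step 2: a product formula.* For 0 ≤ j ≤ Q−1 write j = Σ_{i<f} d_iℓ^i in base ℓ. Define y₀ = j/(1−Q) and y_i = d_i+ℓy_{i+1}, so that y_f = y₀. We claim that

$$\prod_{i=0}^{f-1}w(y_i)=\begin{cases}-J_j&j<Q-1,\\ Q&j=Q-1.\end{cases}\tag{4.2}$$

For j = 0, (Q−1)/2 and Q−1 this follows from the values above, since J₀ = −1 and J_{(Q−1)/2} = −φ(−1).

For any other j, put z_i = ½+y_i. This is a nonzero rational number in (−½,½). Let e_i = 1 if z_i < 0, and e_i = 0 otherwise. In terms of Gauss sums, J_j = (−1)^j G(ω^{−j})G(ω^jφ)/G(φ). The Gross–Koblitz formula [GK] therefore gives

$$-J_j=\prod_i(-1)^{d_i}(-\ell)^{e_i}\,\frac{\Gamma_\ell(-y_i)\,\Gamma_\ell(z_i+e_i)}{\Gamma_\ell(\frac12)} .$$

The ratio −ℓΓ_ℓ(z_i+1)/Γ_ℓ(z_i) equals ℓz_i if d_i ≠ h, and equals ℓ if d_i = h. So (4.2) reduces to

$$\prod_{z_i<0}\ell z_i\Big/\prod_{z_i<0,\ d_i=h}z_i=\prod_{d_i>h}\ell z_{i+1}.$$

Now ℓz_{i+1} = z_i+h−d_i. Hence z_{i+1} < 0 exactly when d_i > h, or when d_i = h and z_i < 0. In the second case ℓz_{i+1} = z_i. Shifting the index in the numerator proves the identity.

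*Step 3: an operator.* Put τ = ω(t). On the Tate algebra W(k)[1/ℓ]⟨y⟩ define

$$(\mathcal L_\tau\psi)(y)=\sum_{d=0}^{\ell-1}\tau^d\,w(d+\ell y)^n\,\psi(d+\ell y),\qquad \mathcal L=\mathcal L_{\tau^{\ell^{f-1}}}\circ\dots\circ\mathcal L_{\tau^\ell}\circ\mathcal L_\tau .$$

These operators are completely continuous, so they have traces and Fredholm determinants [Se1].

An operator ψ(y) ↦ b(y)ψ(j+Qy) is triangular in the basis (y−y₀)^i, where y₀ = j/(1−Q). Its trace is b(y₀)/(1−Q). By (4.1) and (4.2),

$$\operatorname{tr}\mathcal L=\operatorname{tr}(\mathrm{Frob}\mid H_n(t))+Q^n/(1-Q).$$

Applying this over all finite extensions of k gives

$$\det(1-X\mathcal L)=\det(1-X\,\mathrm{Frob}\mid H_n(t))\prod_{i\ge n}(1-Q^iX).\tag{4.3}$$

*Step 4: the slopes.* In the basis 1, y, y², …, the matrix of ℒ_τ is ΔB. Here Δ = diag(1,ℓ,ℓ²,…), and B_{ji} ∈ W(k) is the coefficient of Y^j in Σ_d τ^d w(d+Y)^n(d+Y)^i.

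Because n is a power of ℓ, we have w(d+Y)^n ≡ w(d) mod (ℓ, Y^n). So the upper left n×n block of B is triangular modulo ℓ, and each diagonal entry is

$$\sum_d w(d)\,t^d=(1-t)^h\ne0 .$$

The matrix ℓ^{−r(r−1)/2}Λ^rΔ is integral, and modulo ℓ it is the projection onto 1∧y∧…∧y^{r−1}. It follows that tr Λ^rℒ is divisible by Q^{r(r−1)/2}. The quotient is congruent to the product of the leading r×r minors of the f matrices B, so it is a unit for r ≤ n.

The first n slopes of (4.3) are therefore 0, f, …, (n−1)f. None of them comes from the infinite product. ∎

**Proposition 4.2.** Let F be totally real, and let v be a place above an odd prime ℓ. Suppose that v(u) < 0, or that n is a power of ℓ and v(2−u) = 0. Then the semisimplification of the ℓ-adic representation V_n(u) is ordinary at v.

*Proof.* We first show that the Weil–Deligne representation at v has Frobenius slopes −g,…,g, where the cardinality Q of the residue field has slope 1. By strict compatibility we may use ℓ′-adic cohomology with ℓ′ ≠ ℓ. We may also pass to a finite extension and use (2.1).

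If v(u) < 0, choose t with v(t) > 0. The sheaf ℋ_n is tame along t = 0, so inertia acts on H_n(t) through a nonzero power of the local monodromy at 0. The monodromy operator is thus a regular nilpotent. So the Frobenius eigenvalues on V_n(u) are αQ^j for −g ≤ j ≤ g. Orthogonality gives α^n = ±1.

In the second case t is a unit, and t ≢ 1 because (1−t)(1−1/t) = 2−u. So Lemma 4.1 applies.

Now pass to a finite Galois extension of F_v over which the ℓ-adic representation is semistable. In its filtered (φ,N)-module, consider the part with the r smallest slopes. It is stable under φ and N. Its Hodge number is at least the sum of the r smallest Hodge–Tate weights, and this sum is its Newton number. Weak admissibility forces equality, so this part comes from a subrepresentation.

We obtain a canonical flag, which is therefore G_{F_v}-stable. On an open subgroup of inertia its successive quotients are ε^g,…,ε^{−g}. ∎

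## 5. The residual image

In this section ℓ is an odd prime, and m is odd and prime to ℓ. Let R ⊂ O_m(𝔽_ℓ) be the geometric monodromy group of ℋ_m modulo ℓ. Write Ω for the commutator subgroup of an orthogonal group. If m = 1, then R = {±1} and Ω is trivial. This is the only case needed when n is a prime power.

By Levelt's theorem [BH, Theorem 3.5], R is generated by the companion matrices U and Ur of (X−1)^m and (X+1)^m, where r is a reflection. So U and −Ur are regular unipotent. Raising Ur to a large power of ℓ shows that −1 ∈ R.

The group R is absolutely irreducible. Indeed, given a proper nonzero invariant subspace, r acts trivially on it or on the quotient. Then U and Ur would share an eigenvalue.

**Lemma 5.1.** Suppose m ≥ 7 or (m,ℓ) = (3,5). Then R contains Ω, and R is generated by the conjugates of r.

*Proof.* Let R₀ be the normal closure of r. Then R/R₀ is a cyclic ℓ-group. Since Ω is simple and has index 4 in O_m(𝔽_ℓ), the second assertion follows from the first.

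For (m,ℓ) = (3,5), the image of R in PGL₂(𝔽₅) has order divisible by 5 and lies in no Borel subgroup. So it contains PSL₂(𝔽₅).

Let m ≥ 7. By Clifford theory R₀ is absolutely irreducible, because R/R₀ is a cyclic ℓ-group and ℓ ∤ m. We use the Zalesskii–Serezhkin classification of irreducible groups generated by orthogonal reflections over 𝔽_ℓ ([ZS]; see also [EG, Theorem 3.7]). In odd dimension m ≥ 7, such a group contains Ω, or else over 𝔽̄_ℓ it is one of

$$W(B_m),\quad W(D_m),\quad S_{m+1},\quad S_{m+2},\quad W(E_7)$$

in its reflection representation modulo ℓ. We exclude these five cases.

In W(B_m) and W(D_m), the diagonal subgroup is characteristic and acts on the coordinate lines by distinct characters. So U permutes these lines. Being regular unipotent, it does so in a single cycle of ℓ-power length. This contradicts ℓ ∤ m.

The other three groups have no outer automorphisms. So U ∈ ±R₀ by Schur's lemma, and U ∈ R₀ because its order is odd. Thus R₀ = R contains −1, which excludes the symmetric groups.

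Finally suppose R = W(E₇), of order 2¹⁰·3⁴·5·7. The elements U and −Ur have ℓ-power order at least 7, and ℓ ≠ 7. So ℓ = 3, and in the complex reflection representation both have characteristic polynomial (X−1)Φ₉(X). Then U and Ur generate a finite complex hypergeometric group, so their eigenvalues interlace on the unit circle [BH, Theorem 4.8]. But Ur has no eigenvalue between e^{2πi/9} and e^{4πi/9}. ∎

**Lemma 5.2.** If m ≥ 7 and V = 𝔽_ℓ^m, then H¹(R, End V) = 0.

*Proof.* We show that every deformation Ṽ of V over the dual numbers is trivial.

Scale the form so that r is the reflection in a vector v with (v,v) = 2, and call all vectors of that norm *roots*. By Witt's theorem, Ω is transitive on roots, and on linearly independent pairs of roots with a given inner product. (The determinant and spinor norm can be corrected on an orthogonal complement.) So R contains the reflection r_v in every root v.

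Each r_v acts on Ṽ as a reflection. The stabilizer of v in R contains the perfect group Ω(v^⊥) with 2-power index, so it has no quotient of order ℓ. It therefore acts trivially on the (−1)-eigenline of r_v in Ṽ. Hence we can choose generators ṽ of these lines, lifting v, in an R-equivariant way.

Write r_v(y) = y−λ_v(y)ṽ on Ṽ. For independent roots v and w, the value λ_v(w̃) depends only on a = (v,w). Call it [a]; it lifts a.

Given a, b ∈ 𝔽_ℓ, choose linearly independent roots v, w, x with

$$(v,w)=a,\qquad (x,v)=1,\qquad (x,w)=b.$$

This is possible because V contains three orthogonal hyperbolic planes. The chosen lift of r_v(w) is w̃−[a]ṽ. Applying λ_x gives

$$[b-a]=[b]-[a][1].$$

Taking a = b = 0 gives [0] = 0. Taking a = b = 1 then gives [1] = 1. So a ↦ [a] is additive, and [a] = a.

The lift of −v is r_v(ṽ) = −ṽ, and λ_v(ṽ) = 2. Thus λ_x(ṽ) = (x,v) for all roots x and v. The λ_x span the dual of Ṽ. So the ṽ satisfy every 𝔽_ℓ-linear relation that the roots satisfy, and v ↦ ṽ extends to an equivariant splitting. ∎

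**Lemma 5.3.** Let q > 1 be a power of ℓ. Let V = ⊕_{i∈ℤ/q}V_i, where the V_i are copies of a nondegenerate m-dimensional quadratic space over 𝔽_ℓ. Let Γ ⊂ O(V₀) ≀ S_q have permutation image D and contain ∏_i(±Ω(V_i)). Let Γ₀ be the stabilizer of V₀, and Γ̄₀ its image in PGL(V₀). If H¹(Γ̄₀, End⁰V₀) = 0, then Γ is adequate.

*Proof.* Let N be the kernel of Γ → D, and let Z = {±1}^q ⊂ N. Every composition factor of N, and of Γ₀, has order 2 or is nonabelian simple. Hence H¹(Γ,𝔽_ℓ) = H¹(D,𝔽_ℓ) = 0.

Since ℓ ∤ m, we have

$$\operatorname{End}(V)/\mathbb F_\ell=(P/\mathbb F_\ell)\ \oplus\ \operatorname{Ind}_{\Gamma_0}^\Gamma\operatorname{End}^0V_0\ \oplus\ \bigoplus_{i\ne j}\operatorname{Hom}(V_i,V_j),$$

where P is the permutation module of D on ℤ/q. We treat the three summands in turn.

* We have H¹(Γ,P/𝔽_ℓ) = H¹(D,P/𝔽_ℓ). This injects into H²(D,𝔽_ℓ), because P is induced from a group of order 2. And H²(D,𝔽_ℓ) = 0, because inversion acts by −1 on H²(ℤ/q,𝔽_ℓ).
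* The kernel of Γ₀ → Γ̄₀ has no quotient of order ℓ. By Shapiro's lemma and inflation–restriction, H¹ of the second summand is H¹(Γ̄₀, End⁰V₀) = 0.
* The normal 2-subgroup Z has no invariants on the third summand, so its cohomology vanishes.

It remains to show that the span 𝒮 of the semisimple elements is End(V). This also proves absolute irreducibility.

Since m is odd, V_i has an orthogonal basis of vectors of equal norm. The sign changes and the cyclic shift of this basis generate an absolutely irreducible subgroup B_i ⊂ ±Ω(V_i) of order prime to ℓ. The group ∏B_i spans ⊕End(V_i), so this space lies in 𝒮.

For i ≠ j, some reflection in D exchanges i and j. Lift it to an element γ ∈ Γ of 2-power order. Then ⟨γ,Z⟩ is a 2-group, so 𝒮 contains π_jγ, where π_j is the projection onto V_j. This element is an isomorphism V_i → V_j, extended by zero. Its conjugates under B_j also lie in 𝒮, and they span Hom(V_i,V_j). ∎

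### Generic parameters

For each odd n > 1 we now fix a prime ℓ. Take ℓ = 5 if n = 5·3^b with b ≥ 1. Otherwise take the smallest prime factor of n. Let q be the ℓ-part of n, and m = n/q. Then

$$m=1,\qquad\text{or}\quad m\ge7,\qquad\text{or}\quad (m,\ell)=(3,5).$$

Define connected finite étale Galois covers C_n → S_ℚ recursively. Take C₁ trivial. For n > 1, choose C_n so that

* its function field contains ζ_q and s;
* it trivializes the pushforward along P_q of the reduction of 𝒱_m⊗χ;
* it dominates the pullback of C_m along u₁.

Call u ∈ F *n-generic* if the image of G_F in the Galois group of C_n contains the geometric Galois group. By Hilbert irreducibility, the remaining u form a thin set. If u is n-generic over F, then u₁ is m-generic over K, because the geometric Galois group of C_n over the u₁-line surjects onto that of C_m.

**Proposition 5.4.** If u is n-generic, then

$$\operatorname{Gal}(L/F(\zeta_q))=D\quad\text{and}\quad I(G_{F(\zeta_q)})\text{ is adequate.}\tag{$*$}$$

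*Proof.* The cover s ↦ u has geometric group D, which gives the first claim.

Adjoining the scalar −1 does not affect adequacy. So put Γ = ±I(G_{F(ζ_q)}), and ignore the scalar character in (3.1).

On the s-line, the geometric monodromy of ⊕_i H̄_m(ζ_q^i s) surjects onto R in each factor. Inertia at s = ζ_q^{−i} is a reflection in the i-th factor and is trivial in the others. Since R is normally generated by that reflection, Γ contains R^q, and hence contains ∏(±Ω(V_i)).

It remains to check the cohomological hypothesis of Lemma 5.3. It is vacuous for m = 1. For m ≥ 7 it follows from Lemma 5.2, because the image of R has index at most 2 in Γ̄₀.

Let (m,ℓ) = (3,5). The map s ↦ u₁ ramifies at s = 1, so a generator of inertia at u₁ = 2 has square ±r on V₀. Thus Γ̄₀ has an element of order 4, and Γ̄₀ = PGL₂(𝔽₅).

The module End⁰V₀ is the sum of the adjoint module Ad and the Steinberg module, and the latter is projective. For a Sylow 5-subgroup C, the group H¹(C,Ad) is a line on which the diagonal torus acts by α^{−2}, where α is the root. This character is nontrivial on the torus of PGL₂(𝔽₅). So H¹(Γ̄₀,Ad) = 0. ∎

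## 6. Automorphy

**Proposition 6.1.** Keep the notation of §3. Let F be totally real, and suppose that all conjugates of u lie in (−2,2). Assume (∗). Assume that V_n(u) and V_m(u₁) are ordinary at all places above ℓ, and that V_m(u₁) is automorphic over K. Then V_n(u) is automorphic over F.

*Proof.* Put ρ = V_n(u). By Proposition 3.1, ρ̄ ≅ I.

*The fields.* If u = 2cos ϑ, the roots of P_q(x) = u are the real numbers 2cos((ϑ+2πj)/q). So the Galois closure K̃ of K/F is totally real. It is also solvable.

By [CHT, Lemma 4.1.2], choose an imaginary CM field E₁, solvable and Galois over F, such that

* E₁ is linearly disjoint over F from the compositum of L and the field cut out by ρ̄;
* the places of E₁⁺ above ℓ split completely in K̃E₁.

Put E = E₁(ζ_q+ζ_q^{−1}). Then ζ_ℓ ∉ E, and ρ̄(G_{E(ζ_ℓ)}) = I(G_{F(ζ_q)}) is adequate.

Put M = KE and M̃ = K̃E. These are CM fields, with [M:E] = q and Gal(M̃/E) = D. Let E′/E be the quadratic subextension over which M̃ is cyclic of degree q.

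*An ordinary lift.* From each conjugate pair of places of E above ℓ choose one, and number the places of M above it w₁,…,w_q. Assign the integer i to each embedding M → ℚ̄_ℓ inducing w_i, and −i to its complex conjugate. Since M is CM, some algebraic Hecke character has an ℓ-adic realization θ₀ with these Hodge–Tate weights.

Let θ = (θ₀/θ₀^c)^A, where c denotes complex conjugation and A ≥ m is chosen so that θ̄ = 1. Put

$$\rho'=\operatorname{Ind}_{G_M}^{G_E}\big(\sigma|_{G_M}\otimes\theta\big).$$

This representation is conjugate self-dual, and its reduction is ρ̄|_{G_E}.

At a place above ℓ, it is a direct sum of q ordinary representations of dimension m. For every embedding inducing that place, the weights of the i-th summand are m consecutive integers centred at ±2Ai. The sign depends only on the place. These intervals are disjoint and are ordered in the same way for all the embeddings. So ρ′ is ordinary.

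*The lift is automorphic.* The representation ρ′ is irreducible of odd dimension, so it stays irreducible over the quadratic extension E′. Moreover

$$\rho'|_{G_{E'}}=\operatorname{Ind}_{G_{\tilde M}}^{G_{E'}}\big((\sigma\otimes\theta)|_{G_{\tilde M}}\big).$$

Thus (σ⊗θ)|_{G_M̃} is irreducible, and its conjugates under Gal(M̃/E′) are distinct. It is automorphic by solvable base change and twisting.

Its cyclic automorphic induction to E′ is therefore cuspidal. It is conjugate self-dual. It is regular algebraic because n is odd and its archimedean exponents are distinct integers at each embedding. So ρ′|_{G_{E′}} is automorphic, and by descent so is ρ′.

Theorem 2.1 now shows that ρ|_{G_E} is automorphic. Solvable descent to F finishes the proof. ∎

**Proof of Theorem A.** Let Θ consist of ±2 and the u that are not n-generic. We argue by induction on odd n ≥ 1, for all F at once. For n = 1, the representation V₁(u) is a quadratic character.

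Let n > 1, and choose ℓ, q and m as in §5. Proposition 5.4 gives (∗), and Proposition 4.2 shows that V_n(u) is ordinary above ℓ.

If n is a prime power, then m = 1 and Proposition 6.1 applies at once. The weaker form of condition (2) suffices here, since v(2−u) < 0 is equivalent to v(u) < 0.

Otherwise, K is totally real and the conjugates of u₁ lie in (−2,2). Since P_q has integer coefficients, u₁ has negative valuation at every place above n. So V_m(u₁) is ordinary above ℓ. As u₁ is m-generic, V_m(u₁) is automorphic by induction. Apply Proposition 6.1. ∎

**Proof of Theorem B.** Here q = n and m = 1. By Propositions 4.2 and 6.1, it suffices to check (∗).

The field ℚ(t) is imaginary quadratic and differs from ℚ(√−ℓ). So t ∉ ℚ(ζ_n) and ζ_ℓ ∉ ℚ(t).

An ℓ-th root of t in ℚ(t) would have norm 1, and its trace would be a rational root of P_ℓ(x) = u. Hence X^ℓ−t is irreducible over ℚ(t). It defines a non-Galois extension, because ζ_ℓ ∉ ℚ(t). So it has no root in the abelian extension ℚ(t,ζ_n). Kummer theory now gives Gal(L/ℚ(ζ_n)) = D.

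The prime p ramifies in ℚ(t), and t is a unit there. From (1−t)² = −t(2−u), we see that 1−t has positive odd valuation at the prime above p. That prime is unramified in L/ℚ(t).

Fix a prime of L above p. Exactly one factor in 1−t = ∏_i(1−ζ_n^i s) is a non-unit there, and its valuation is odd. Conjugating this prime shows that the n factors are independent modulo squares in L. By (3.1), ±I(G_L) = {±1}^n. Lemma 5.3 gives (∗). ∎

**Proof of Corollary C.** Conditions (1) and (2) of Theorem A hold for a positive proportion of u ∈ ℚ, and thin sets have density zero.

The geometric monodromy group of ℋ_n is irreducible and contains a regular unipotent, so it is infinite and primitive. By [BH, Theorem 6.5], its Zariski closure is O_n. Fix ℓ. Outside a thin set of u, the image of G_ℚ on V_n(u) contains the geometric ℓ-adic monodromy group [Se2, §10.6].

For the remaining u, local–global compatibility gives L(s,V_n(u)) = L(s,π) with π cuspidal on GL_n(𝔸_ℚ). This function is entire by Godement–Jacquet.

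As in Proposition 4.2, the monodromy operator is nonzero at every odd prime dividing the denominator of u. This property is invariant under twisting. Allowing new primes in the denominator therefore gives infinitely many twist classes. This proves (1).

For (2), twist π by its central character, which is quadratic. The result is self-dual and cuspidal, with trivial central character and infinitesimal character (g,…,−g). It is a simple generic parameter for Sp_{2g}, so its global component group is trivial. By [Ar, Theorem 1.5.2], every member of its packet occurs in the discrete spectrum.

Choose the unramified member at each good prime. At infinity choose the holomorphic discrete series with Harish-Chandra parameter (g,…,1), whose lowest K-type is det^{g+1}. A discrete automorphic representation with tempered archimedean component is cuspidal [Wa]. A lowest weight vector gives the required Siegel cusp form. ∎
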